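\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\boH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\title[Singular stable minimal hypersurfaces in $\R^6$]
{Stable minimal hypersurfaces in $\R^6$ with a singular set of codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a two-sided stable minimal hypersurface of $\R^6$ is flat as soon as
it is complete away from a closed set of Hausdorff dimension less than
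$(1+\sqrt{10})/2\simeq2.08$. No properness, embeddedness or area bound is
assumed. Thus every two-dimensional singular set is allowed, whereas the
statement fails for some three-dimensional ones.
\end{abstract}

\maketitle

\section{Introduction}

Let $F:M^n\looparrowright\R^{n+1}$ be a minimal immersion with second fundamental
form $A$. It is two-sided if it has a global unit normal, and it is then called
stable if
\begin{equation}\label{eq:stab}
\int_M|A|^2\phi^2\le\int_M|\nabla\phi|^2
\end{equation}
for every compactly supported Lipschitz function $\phi$. Mazet \cite{Maz} proved
that, for $n=5$, a complete connected immersion of this kind is a hyperplane. We
show that completeness is only needed away from a set whose dimension is three
less than that of $M$.

If $W\subset\R^{n+1}$ is open, we say that $F:M\looparrowright W$ is
\emph{complete over $W$} if every Cauchy sequence of $M$ whose image converges in
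$W$ is convergent. For $W=\R^{n+1}$, this is the completeness of $M$. We set
\[
d_*=\frac{1+\sqrt{10}}2\simeq2.08.
\]

\begin{Thm}\label{th:main}
Let $S\subset\R^6$ be a closed set of Hausdorff dimension less than $d_*$, for
instance at most $2$. Let $F:M^5\looparrowright\R^6\setminus S$ be a connected,
two-sided, stable minimal immersion which is complete over $\R^6\setminus S$.
Then $F$ is an isometry onto $P\setminus S$ for some affine hyperplane $P$.
\end{Thm}

Mazet's theorem is the case $S=\emptyset$. The conclusion fails for some locally
finite unions of parallel $3$-planes (Remark~\ref{rmk:example}). So the theorem
gives the optimal dimension when $S$ is a submanifold or a locally finite union
of submanifolds. For general closed sets, the natural conjecture is that
$\boH^3(S)=0$ suffices. We do not prove this, and the dimensions in $[d_*,3)$
remain open.

For complete hypersurfaces, the stable Bernstein problem was solved in $\R^3$ by
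do Carmo and Peng \cite{DoPe}, Fischer-Colbrie and Schoen \cite{FCSc} and
Pogorelov \cite{Pog}, in $\R^4$ by Chodosh and Li \cite{ChLi}, in $\R^5$ by
Chodosh, Li, Minter and Stryker \cite{CLMS}, and in $\R^6$ in \cite{Maz}. The last
case, $\R^7$, was recently settled by Hong, Li and Wang \cite{HLW}.

When the area is locally bounded, singular sets of vanishing $\boH^{n-2}$ measure
are covered by the regularity theory of Schoen and Simon \cite{ScSi} and its
extensions to immersions, see Bellettini \cite{Bel} and Minter and Xiao
\cite{MiXi}. Much less is known without an area bound. Isolated singularities of
stable surfaces in $\R^3$ were studied by Gulliver and Lawson \cite{GuLa} and by
Meeks, P\'erez and Ros \cite{MPR}. The closest result to ours is \cite{Sing},
which answers a question of Chodosh by treating the case where $S$ is one point
and $3\le n\le5$.

Theorem~\ref{th:main} follows from a curvature estimate which does not involve the
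distance to $S$.

\begin{Thm}\label{th:local}
For every $d\in[2,d_*)$ there is a constant $C(d)$ with the following property.
Let $U\subset\R^6$ be open and $S\subset U$ be relatively closed with
$\boH^d(S)=0$. Let $F:M^5\looparrowright U\setminus S$ be a two-sided stable
minimal immersion which is complete over $U\setminus S$. If $o\in M$ and the ball
$B_R(F(o))$ is contained in $U$, then $|A|(o)\le C(d)/R$.
\end{Thm}

Taking the product with $\R^{5-n}$ gives the lower dimensions.

\begin{Cor}
For $n=3,4$, Theorem~\ref{th:main} holds for $M^n\looparrowright\R^{n+1}\setminus S$
if $S$ has Hausdorff dimension less than $d_*-(5-n)$, in particular if it has
dimension at most $n-3$.
\end{Cor}

We work with the Green function $G$ of $M$ instead of the $\mu$-bubbles of
\cite{Maz}. Its use in this problem goes back to \cite{ChLi}, see also
\cite{CCMMR}. The proof has three steps.

The first step deals with $S$. The area of $M$ may be infinite near $S$, but the
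measure $G\,dv$ has Euclidean growth on extrinsic balls. We combine stability with
the Bochner formula to get an inequality whose only error term is an integral with
respect to this measure. The inequality survives when $|\nabla\log G|$ is
truncated by a power $m$ slightly below $\frac12$, and this is what allows $S$ to
have dimension $3-2m>2$. Removing the truncation gives $L^4$ bounds for
$\nabla\log G$ and $A$ up to $S$.

With these bounds we can integrate by parts between two level sets of $G$ as if
$S$ were absent. The second step is then a five-dimensional version of the first
step of \cite{HLW}. The weighted identities of Section~\ref{sec:weighted}, the way
they are combined, and the continuation in the exponent used in
Lemma~\ref{lem:limit} are taken from that paper.

In the last step, a formula of Colding \cite{Col} and a mean value inequality turn
the integral estimates into a pointwise one. We do not use the stable Bernstein
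theorem for complete hypersurfaces.

\subsection*{Organization}
Section~\ref{sec:prelim} collects the classical identities and the properties of
$G$. The $L^4$ bounds are proved in Section~\ref{sec:across} and the weighted
estimates in Section~\ref{sec:weighted}. Section~\ref{sec:proof} contains the
proofs of Theorems~\ref{th:local} and~\ref{th:main}, and the counterexample.

\section{Preliminaries}\label{sec:prelim}

From now on $d,U,S,F,o,R$ are as in Theorem~\ref{th:local}, and we may assume that
$M$ is connected. The letter $C$ denotes constants depending only on $d$, unless
otherwise stated. We set
\[
m=\frac{3-d}2\in\Big(\frac{5-\sqrt{10}}4,\frac12\Big],\qquad p=2+2m=5-d.
\]
The assumption $d<d_*$ is used only through the inequalities
\begin{equation}\label{eq:mu}
2\mu-\tfrac34-\tfrac45\mu^2>0,\qquad 2\mu-\tfrac35-\mu^2>0
\qquad\text{for }\mu\in\{m,1\}.
\end{equation}

Since $\tr A=0$, we have $|AX|^2\le\frac45|A|^2|X|^2$ for every vector $X$. The
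Gauss and Codazzi equations give $\operatorname{Ric}=-A^2$ and
$\Div(A^2)=\frac12\nabla|A|^2$. We use the Simons identity and the refined Kato
inequality (see \cite{SSY}):
\begin{equation}\label{eq:simons}
\tfrac12\Delta|A|^2=|\nabla A|^2-|A|^4,\qquad
|\nabla A|^2\ge\tfrac75|\nabla|A||^2.
\end{equation}
For a harmonic function $f$, we have the Bochner formula and
$|\nabla^2f|^2\ge\frac54|\nabla|\nabla f||^2$. Hence, where the logarithms are
defined,
\begin{align}
\Delta\log|A|&\ge-|A|^2-\tfrac35|\nabla\log|A||^2,\label{eq:logA}\\
\Delta\log|\nabla f|&\ge-\tfrac45|A|^2-\tfrac34|\nabla\log|\nabla f||^2.
\label{eq:logG}
\end{align}

The coordinates of $F$ are harmonic. So, for $z\in\R^6$ and $\rho\ge0$,
\[
-\Delta(\rho^2+|F-z|^2)^{-3/2}\ge15\rho^2(\rho^2+|F-z|^2)^{-7/2}.
\]
For $\rho>0$, the right-hand side is at least $\rho^{-5}$ on $F^{-1}(B_\rho(z))$.
Consider the Dirichlet Green functions with pole $o$ of a smooth exhaustion of
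$M$. They are asymptotic to $(8\pi^2)^{-1}\dist(o,\cdot)^{-3}$ at $o$. By the
maximum principle and Green's formula, they increase to a function $G=G_o$ with
$-\Delta G=\delta_o$ and
\begin{equation}\label{eq:green}
G\le|F-F(o)|^{-3},\qquad
\int_{F^{-1}(B_\rho(z))}G\le\rho^5\big(\rho^2+|F(o)-z|^2\big)^{-3/2}.
\end{equation}
The function $G$ is bounded outside any neighborhood of $o$, and its rescalings at
$o$ converge smoothly to the Euclidean Green function. Replacing $F$ by
$\lambda F$ replaces $G$ by $\lambda^{-3}G$. We write
\[
\tau=-\log G,\qquad Y=\nabla\log G,\qquad y=|Y|,
\]
so that $\Div Y=-y^2$ on $M\setminus\{o\}$. By analyticity, the zero set of $y$ is
negligible, and so is that of $|A|$ unless $A\equiv0$.

A \emph{slab} is a set $\{t\le G\le t'\}$ with $R^{-3}<t<t'<\infty$. By
\eqref{eq:green}, a slab has finite volume and its image lies in a compact subset
of $U$. It need not be compact.

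\section{Integral estimates across the singular set}\label{sec:across}

The aim of this section is the following result.

\begin{Thm}\label{th:L4}
Let $K\subset U$ be compact. Let $\psi\ge0$ be a bounded, locally Lipschitz
function on $M$ which is supported in $F^{-1}(K)$ and vanishes near $o$. Then
\begin{equation}\label{eq:L4Y}
\int_MG\psi^4\big(y^4+|\nabla y|^2\big)\le C\int_MG|\nabla\psi|^4.
\end{equation}
If $\psi$ is supported in a slab, then also
\begin{equation}\label{eq:L4A}
\int_M\psi^4\big(|A|^4+|\nabla|A||^2\big)\le C\int_M|\nabla\psi|^4.
\end{equation}
\end{Thm}

\subsection{Cut-off functions}

\begin{Lem}\label{lem:cutoff}
Let $K\subset U$ be compact. There are compactly supported Lipschitz functions
$\chi_j:M\to[0,1]$, equal to $1$ on any given compact set for $j$ large, such that
$\int_{F^{-1}(K)}G|\nabla\chi_j|^p\to0$.
\end{Lem}

\begin{proof}
Cover $S\cap K$ by finitely many balls $B_{\rho_i}(z_i)$ with $z_i\in S\cap K$ and
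$\sum\rho_i^d\le1/j$. Let $\xi_j(x)$ be the minimum of $1$ and of the numbers
$(|x-z_i|/\rho_i-1)_+$. Since $F(o)\notin S$, \eqref{eq:green} gives
\[
\int_MG|\nabla(\xi_j\circ F)|^p\le\sum_i\rho_i^{-p}\int_{F^{-1}(B_{2\rho_i}(z_i))}G
\le32\dist(F(o),S\cap K)^{-3}\sum_i\rho_i^d\longrightarrow0.
\]

Choose a smooth function $\lambda\ge1$ on $U\setminus S$ such that
$\lambda^2g_{\mathrm{eucl}}$ is complete. Its pull-back to $M$ is complete because
$F$ is complete over $U\setminus S$. So the corresponding distance $\varrho$ to
$o$ is proper, and $|\nabla\varrho|\le\lambda\circ F$. The function $\lambda$ is
bounded on $K\cap\operatorname{supp}\xi_j$, and $\int_{F^{-1}(K)}G<\infty$. Hence
$\chi_j=(\xi_j\circ F)\min(1,(2-\varrho/N_j)_+)$ has the required properties if
$N_j\ge j$ is large enough.
\end{proof}

\subsection{Truncated inequalities}

For $L>0$, let $\Phi(s)=\min(s,L^{1-m}s^m)$ and $\mu(s)=s\Phi'(s)/\Phi(s)$. Thus
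$\mu$ takes the values $1$ and $m$.

\begin{Prop}
If $\phi$ is Lipschitz with compact support in $M\setminus\{o\}$, then
\begin{align}
\int_MG\phi^2\big(y^2\Phi(y)^2+|\nabla\Phi(y)|^2\big)
&\le C\int_MG\,\Phi(y)^2|\nabla\phi|^2,\label{eq:truncY}\\
\int_M\phi^2\big(|A|^2\Phi(|A|)^2+|\nabla\Phi(|A|)|^2\big)
&\le C\int_M\Phi(|A|)^2|\nabla\phi|^2,\label{eq:truncA}
\end{align}
with $C$ independent of $L$.
\end{Prop}

\begin{proof}
For a locally Lipschitz function $f$, \eqref{eq:stab} applied to $f\phi$ reads
\begin{equation}\label{eq:stabf}
\int_M\phi^2\big(|\nabla f|^2-|A|^2f^2\big)\ge
-\int_M\big(2\phi f\,\nabla f\cdot\nabla\phi+f^2|\nabla\phi|^2\big).
\end{equation}
Let $X=\nabla\log y$. Since $\log y=\log|\nabla G|-\log G$, \eqref{eq:logG} gives
\[
\Div X\ge y^2-\tfrac45|A|^2-\tfrac34|X+Y|^2.
\]
Set $\Psi(s)=\int_0^s(\frac12+\frac45\mu(\sigma))\Phi(\sigma)^2\frac{d\sigma}\sigma$,
so that $0\le\Psi\le2\Phi^2$. With $\Phi,\Psi,\mu$ evaluated at $y$, define
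\[
V=G(\Phi^2X+\Psi Y),\qquad f=G^{1/2}\Phi.
\]
The field $V$ is locally Lipschitz, because $\Phi^2X=\frac12\nabla y^2$ where
$y\le L$. Using $\Div(GY)=0$ and $\nabla f=f(\mu X+\frac12Y)$, we get, almost
everywhere,
\begin{align*}
\Div V&=f^2\big(\Div X+2\mu|X|^2+(\tfrac32+\tfrac45\mu)X\cdot Y\big)\\
&\ge f^2\big(\tfrac14y^2+(2\mu-\tfrac34)|X|^2+\tfrac45\mu X\cdot Y-\tfrac45|A|^2\big)\\
&=\tfrac45\big(|\nabla f|^2-|A|^2f^2\big)
+f^2\big(\tfrac1{20}y^2+(2\mu-\tfrac34-\tfrac45\mu^2)|X|^2\big).
\end{align*}
We multiply by $\phi^2$, integrate by parts, and use \eqref{eq:stabf} and
\eqref{eq:mu}. Since $|V|+f|\nabla f|\le Cf^2(|X|+y)$, Young's inequality gives
$\int\phi^2f^2(y^2+|X|^2)\le C\int f^2|\nabla\phi|^2$. This proves
\eqref{eq:truncY}.

Now let $X=\nabla\log|A|$ and $f=\Phi(|A|)$. By \eqref{eq:logA},
\[
\Div(f^2X)\ge|\nabla f|^2-|A|^2f^2+(2\mu-\tfrac35-\mu^2)f^2|X|^2.
\]
The same argument gives $\int\phi^2|\nabla f|^2\le C\int f^2|\nabla\phi|^2$. A
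further application of \eqref{eq:stab} to $f\phi$ gives \eqref{eq:truncA}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:L4}}

Take $\phi=\psi^2\chi_j^{1+m}$ in \eqref{eq:truncY}. We have
\[
|\nabla\phi|^2\le8\psi^2\chi_j^p|\nabla\psi|^2+8\psi^4\chi_j^{2m}|\nabla\chi_j|^2.
\]
Let $\theta>0$ and write $\Phi=\Phi(y)$. We use $\Phi\le y$ where
$|\nabla\psi|^2>\theta y^2\psi^2$, and $\Phi\le L^{1-m}y^m$ where
$|\nabla\chi_j|^2>\theta y^2\chi_j^2$. This yields
\begin{align*}
\Phi^2\psi^2\chi_j^p|\nabla\psi|^2&\le\theta y^2\Phi^2\phi^2+\theta^{-1}|\nabla\psi|^4,\\
\Phi^2\psi^4\chi_j^{2m}|\nabla\chi_j|^2&\le\theta y^2\Phi^2\phi^2
+\theta^{-m}L^{2-2m}\psi^4|\nabla\chi_j|^p.
\end{align*}
As $\phi$ has compact support, the terms in $\theta y^2\Phi^2\phi^2$ can be
absorbed for $\theta$ small. So
\[
\int_MG\phi^2\big(y^2\Phi^2+|\nabla\Phi|^2\big)\le
C\int_MG|\nabla\psi|^4+CL^{2-2m}\int_MG\psi^4|\nabla\chi_j|^p.
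\]
We first let $j\to\infty$, which removes the last term by Lemma~\ref{lem:cutoff},
and then $L\to\infty$. Fatou's lemma gives \eqref{eq:L4Y}. The proof of
\eqref{eq:L4A} from \eqref{eq:truncA} is identical, since $G$ is bounded from
below on a slab. \qed

\subsection{Integration by parts on slabs}

Let $w=|A|+y$. Given a slab, apply \eqref{eq:L4Y} to a function equal to $1$ on
it, obtained as the product of a cut-off near $o$ and of a cut-off in $\R^6$. The
right-hand side is finite by \eqref{eq:green}. Then apply \eqref{eq:L4A} to a
function of $G$. We find that
\begin{equation}\label{eq:finite}
\mathcal E:=w^4+|\nabla y|^2+|\nabla|A||^2\quad\text{is integrable on every slab.}
\end{equation}

\begin{Lem}\label{lem:stokes}
\begin{enumerate}
\item Let $\phi$ be locally Lipschitz and supported in a slab, with
$\nabla\phi\in L^2$. Then $\phi$ is a pointwise limit of compactly supported
Lipschitz functions, supported in $\operatorname{supp}\phi$, whose gradients
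converge to $\nabla\phi$ in $L^2$. In particular \eqref{eq:stab} holds for $\phi$.
\item Let $V$ be a locally Lipschitz vector field on $M\setminus\{o\}$ which
vanishes on $\{G\le t\}$ for some $t>R^{-3}$. Assume that $V/(1+w)\in L^2$ and
$(\Div V)_-\in L^1$ on every slab. Then $\Div V$ is integrable on slabs and, for
small geodesic balls $\mathcal B_\rho$ centered at $o$,
\[
\int_{M\setminus\mathcal B_\rho}\Div V=-\int_{\partial\mathcal B_\rho}V\cdot\partial_\rho.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
By H\"older's inequality, $\nabla\chi_j\to0$ in $L^2$ on a given slab. For (1),
truncate $\phi$ at the levels $\pm L$, multiply by $\chi_j$, and let $j\to\infty$
and then $L\to\infty$.

For (2), let $\sigma_L=\min(1,(2-w/L)_+)$ with $L\ge1$, and apply the divergence
theorem to $\chi_j\sigma_LV$ on $M\setminus\mathcal B_\rho$. On this set, $V$ is
supported in a slab. Since $\sigma_LV\in L^2$, the term containing $\nabla\chi_j$
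tends to $0$ as $j\to\infty$. Moreover
$|V||\nabla\sigma_L|\le3\frac{|V|}{1+w}|\nabla w|\mathbf 1_{\{w>L\}}$, whose
integral tends to $0$ as $L\to\infty$ by \eqref{eq:finite}. Fatou's lemma shows
that $\Div V$ is integrable, and dominated convergence gives the formula.
\end{proof}

\section{Weighted estimates}\label{sec:weighted}

Here $\eta\ge0$ is a $C^1$ function of $\tau$ which is supported in a slab, and
$\eta'$ is its derivative with respect to $\tau$.

\begin{Thm}\label{th:weighted}
For every $\alpha\in[\frac38,1]$, with $C$ independent of $\alpha$,
\begin{equation}\label{eq:W1}
\int_MG^\alpha\eta^4y^4\le C\int_MG^\alpha\eta'^4y^4.
\end{equation}
Moreover
\begin{equation}\label{eq:W2}
\int_MG^{3/8}\eta^2\big(|A|^2y^2+|A|^4\big)\le C\int_MG^{3/8}\eta'^2|A|^2y^2.
\end{equation}
\end{Thm}

\subsection{Some identities}

For $\alpha\in\R$, let
\[
\eps=\frac{1-\alpha}2,\qquad h=\frac{1+\eps}4,\qquad\kappa=h-\eps=\frac{3\alpha-1}8,
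\]
and consider the traceless symmetric tensor
\[
B=\nabla Y-\eps\,Y\otimes Y+h\,(y^2g-Y\otimes Y).
\]
We write $\Div_\alpha V=G^{-\alpha}\Div(G^\alpha V)=\Div V+\alpha Y\cdot V$. The
Bochner formula for $\log G$ reads
$\Div(y\nabla y)=|\nabla Y|^2-2\nabla Y(Y,Y)-|AY|^2$, and we have
\[
|\nabla Y|^2=|B|^2+2(\eps+h)B(Y,Y)+(\eps^2+4h^2)y^4.
\]
Together with $\Div Y=-y^2$ and $\Div(A^2)=\frac12\nabla|A|^2$, this gives
\begin{align}
\Div_\alpha(y^2Y)&=2B(Y,Y),\label{eq:I1}\\
\Div_\alpha(y\nabla y)&=|B|^2+(2h-1)B(Y,Y)+(1+\eps)\kappa y^4-|AY|^2,\label{eq:I2}\\
\Div_\alpha(|A|^2Y)&=2|A|\nabla|A|\cdot Y-2\eps|A|^2y^2,\label{eq:I3}\\
\Div_\alpha\big(A^2Y-\tfrac12|A|^2Y\big)&=\langle A^2,B\rangle+(1+\kappa)|AY|^2
-\kappa|A|^2y^2.\label{eq:I4}
\end{align}
By \eqref{eq:finite}, Lemma~\ref{lem:stokes} applies to the first three fields,
multiplied by a cut-off in $\tau$. The second one shows that $|B|^2$ is integrable
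on slabs, so the lemma applies to the fourth as well.

Let $\psi$ be a $C^1$ function of $\tau$ supported in a slab. We apply
Lemma~\ref{lem:stokes} to the field $\psi^2|A|\nabla|A|$ and to the function
$\psi|A|$. With \eqref{eq:simons}, this gives the inequality of Schoen, Simon and
Yau \cite{SSY}:
\begin{equation}\label{eq:ssy}
\frac25\int_M\psi^2|\nabla|A||^2\le\int_M|A|^2|\nabla\psi|^2.
\end{equation}

\subsection{Proof of \eqref{eq:W1}}

Let $\alpha\in[\frac38,1]$, so that $\eps\ge0$ and $\kappa>0$. Write
$[f]=\int_MG^\alpha\eta^4f$ and
\[
Z=[y^4],\qquad P=[|A|^2y^2],\qquad b=[|B|^2],\qquad Z'=\int_MG^\alpha\eta'^4y^4.
\]
Theorem~\ref{th:L4}, applied to $G^{(\alpha-1)/4}\eta$ and to $G^{\alpha/4}\eta$,
gives $[\mathcal E]\le C(Z+Z')$. In the computations below, every term that
contains a derivative of $\eta$ is bounded by
\[
C\int_MG^\alpha\big(\eta^3|\eta'|y\,\mathcal E^{3/4}+\eta^2\eta'^2y^2\mathcal E^{1/2}\big).
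\]
By Young's inequality, this is at most $\theta Z+C_\theta Z'$ for every
$\theta>0$. We use $\approx$ and $\lesssim$ for equalities and inequalities which
hold up to such errors.

Integrating \eqref{eq:I1}--\eqref{eq:I4} gives $[B(Y,Y)]\approx0$,
$[|A|\nabla|A|\cdot Y]\approx\eps P$, and
\begin{equation}\label{eq:main}
(1+\kappa)\big(b+(1+\eps)\kappa Z\big)\approx(1+\kappa)[|AY|^2]
\approx\kappa P-[\langle A^2,B\rangle].
\end{equation}
We have $\nabla y+\frac\alpha2yY=BY/y+\frac12yY$. So stability for
$G^{\alpha/2}\eta^2y$ gives
\begin{equation}\label{eq:P}
P\lesssim\big[|B|^2+B(Y,Y)+\tfrac14y^4\big]\approx b+\tfrac14Z.
\end{equation}
By \eqref{eq:ssy} for $\psi=G^{\alpha/2}\eta^2$, we have
$[|\nabla|A||^2]\lesssim\frac58\alpha^2P$. Stability for $\psi|A|$ then gives
\begin{equation}\label{eq:a}
[|A|^4]\lesssim\big(\tfrac58\alpha^2+\alpha\eps+\tfrac14\alpha^2\big)P=qP,
\qquad q=\frac{\alpha(4+3\alpha)}8\le\frac78.
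\end{equation}
Since $\tr A^4\le\frac45|A|^4$, the traceless part of $A^2$ has squared norm at
most $\frac35|A|^4$. Hence
$|\langle A^2,B\rangle|\le\frac34|B|^2+\frac15|A|^4$. Inserting this,
\eqref{eq:a} and \eqref{eq:P} in \eqref{eq:main}, we obtain
\[
(1+\kappa)\big(b+(1+\eps)\kappa Z\big)\lesssim
\tfrac34b+\big(\kappa+\tfrac q5\big)\big(b+\tfrac14Z\big).
\]
Once all the terms are moved to the left, the coefficient of $b$ is
$\frac14-\frac q5>0$. The coefficient of $Z$ is at least
\[
\Big(\frac34+\eps\Big)\kappa-\frac q{20}=\frac{-33\alpha^2+81\alpha-25}{160}.
\]
The numerator is concave, and equals $\frac{47}{64}$ at $\alpha=\frac38$ and $23$
at $\alpha=1$. So $Z\lesssim0$, which gives \eqref{eq:W1}.

\subsection{Proof of \eqref{eq:W2}}

Now $\alpha=\frac38$ and $\eps=\frac5{16}$. Let $P$, $P'$ and $D$ be the integrals
of $G^{3/8}$ against $\eta^2|A|^2y^2$, $\eta'^2|A|^2y^2$ and
$\eta^2|\nabla|A||^2$ respectively. We apply \eqref{eq:ssy} to
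$\psi=G^{3/16}\eta$, and we integrate \eqref{eq:I3} against $G^{3/8}\eta^2$. By
the Cauchy--Schwarz inequality,
\[
\sqrt D\le\sqrt{\tfrac52}\Big(\tfrac3{16}\sqrt P+\sqrt{P'}\Big),\qquad
\tfrac5{16}\sqrt P\le\sqrt D+\sqrt{P'}.
\]
As $3\sqrt{5/2}<5$, we get $P+D\le CP'$. Stability for $\psi|A|$ bounds
$\int G^{3/8}\eta^2|A|^4$ by $C(D+P+P')$. This completes the proof of
Theorem~\ref{th:weighted}. \qed

\section{The singular stable Bernstein problem}\label{sec:proof}

The last ingredient of Theorem~\ref{th:local} is the following estimate.

\begin{Prop}\label{prop:small}
For every $\theta>0$ there is $R_1=R_1(d,\theta)$ such that, if $R\ge R_1$,
\[
\int_{\{G\ge1\}}G^{3/8}\big(|A|^2y^2+|A|^4\big)\le\theta.
\]
\end{Prop}

\subsection{Proof of Proposition~\ref{prop:small}}

\begin{Lem}\label{lem:limit}
Consider a sequence of data $(U_i,S_i,F_i,o_i,R_i)$ as in
Theorem~\ref{th:local}, with $d$ fixed, $R_i\to\infty$, and
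$\int_{\{1\le G\le2\}}y^4$ bounded. Then, along a subsequence,
\begin{gather}
\lim_{T\to\infty}\limsup_{i\to\infty}\int_{\{T\le\tau\le T+3\}}G^{3/8}y^4=0,
\label{eq:lim1}\\
\lim_{i\to\infty}\int_{\{G\ge t\}}G^{3/8}\big(|A|^2y^2+|A|^4\big)=0
\quad\text{for every }t>0.\label{eq:lim2}
\end{gather}
\end{Lem}

\begin{proof}
Let $\Omega_i=\{G\le1,\ |F_i-F_i(o_i)|\le R_i/4\}$. Apply \eqref{eq:L4Y} to the
product of two cut-offs, one between $G=1$ and $G=2$, the other between the
spheres of radii $R_i/4$ and $R_i/2$ about $F_i(o_i)$. With \eqref{eq:green}, this
gives
\[
\int_{\Omega_i}Gy^4\le C\int_{\{1\le G\le2\}}y^4+CR_i^{-2}.
\]
So the images under $\tau$ of the measures $\mathbf 1_{\Omega_i}Gy^4dv$ subconverge
vaguely to a finite measure $\nu$ on $[0,\infty)$. For each $T$, the set
$\{0\le\tau\le T\}$ lies in $\Omega_i$ for $i$ large, by \eqref{eq:green}. Hence
\eqref{eq:W1} passes to the limit:
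\begin{equation}\label{eq:nu}
\int e^{\lambda\tau}\eta^4d\nu\le C\int e^{\lambda\tau}\eta'^4d\nu
\qquad\text{for }\lambda\in[0,\tfrac58]\text{ and }0\le\eta\in C_c^1((0,\infty)).
\end{equation}

Fix $c>0$ with $Cc^4\le\frac12$. Suppose that $\int e^{\lambda\tau}d\nu<\infty$
for some $\lambda\in[0,\frac58]$. By approximation, \eqref{eq:nu} then holds for
$\eta=\eta_0(\tau)\exp(cN\arctan(\tau/N))$, where $N>0$ and $\eta_0$ is a fixed
cut-off equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. On $[2,\infty)$ we
have $|\eta'|\le c\eta$, so that part of the right-hand side can be absorbed.
Letting $N\to\infty$ gives $\int e^{(\lambda+4c)\tau}d\nu<\infty$. Starting from
$\lambda=0$, we reach $\int e^{5\tau/8}d\nu<\infty$ in finitely many steps. This
implies \eqref{eq:lim1}.

Next, apply \eqref{eq:W2} with $\eta$ decreasing from $1$ to $0$ on $[T+1,T+2]$,
increasing from $0$ to $1$ on $[-N-1,-N]$, and equal to $1$ in between. For fixed
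$i$, the error on $[-N-1,-N]$ tends to $0$ as $N\to\infty$, since $A$ is bounded
near $o_i$ and $G^{3/8}y^2=O(\dist(o_i,\cdot)^{-25/8})$ is integrable there. By
\eqref{eq:L4A} and the Cauchy--Schwarz inequality, the other error is at most
$C\int_{\{T\le\tau\le T+3\}}G^{3/8}y^4$. So \eqref{eq:lim2} follows from
\eqref{eq:lim1}.
\end{proof}

It remains to remove the assumption on $\int_{\{1\le G\le2\}}y^4$. Let
$u=G^{1/3}y^2$. For $\alpha=\frac13$ we have $h=\frac13$ and $\kappa=0$, so
\eqref{eq:I1} and \eqref{eq:I2} give Colding's formula \cite{Col}:
\begin{equation}\label{eq:colding}
\Delta u=2G^{1/3}\big(|B|^2-|AY|^2\big)\ge-2G^{1/3}|A|^2y^2.
\end{equation}
At the pole, $u/G$ tends to $z_0=9(8\pi^2)^{2/3}$. Fix a smooth function
$\beta\ge0$, supported in $(\frac12,3)$ and positive on $[1,2]$, with
$\int s\beta(s)\,ds=1$. For $t>2R^{-3}$, set
\[
\Theta(t)=t^{-2}\int_M\beta(G/t)\,u\,|\nabla G|^2.
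\]
This function is continuous by \eqref{eq:finite}, and it tends to $z_0$ as
$t\to\infty$. It is unchanged when $F$ and $t$ are replaced by $\lambda F$ and
$\lambda^{-3}t$. We also have $\int_{\{1\le G\le2\}}y^4\le C\,\Theta(1)$.

\begin{Lem}\label{lem:theta}
There is $R_0=R_0(d)$ such that $\Theta(1)\le2z_0$ whenever $R\ge R_0$.
\end{Lem}

\begin{proof}
Otherwise there is a sequence with $R_i\to\infty$ and $\Theta_i(t_i)=2z_0$ for
some $t_i\ge1$. After a dilation, which increases $R_i$, we have $t_i=1$. So
Lemma~\ref{lem:limit} applies.

Let $f$ satisfy $f(0)=0$ and $f'(s)=\int_s^\infty\beta$. It is linear on
$[0,\frac12]$ and equal to $1$ on $[3,\infty)$. For $T\ge1$, set
$f_T(s)=f(s)\zeta(e^Ts)$, where $\zeta$ is a fixed cut-off equal to $0$ on
$[0,1/e]$ and to $1$ on $[1,\infty)$. Then $0\le f_T(s)\le C\min(1,s)$. Moreover
$f_T''+\beta$ is supported in $[e^{-T-1},e^{-T}]$, where it is bounded by $C/s$.
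For $i$ large, Lemma~\ref{lem:stokes} applies to
\[
V=f_T(G)\nabla u-u\nabla f_T(G),\qquad
\Div V=f_T(G)\Delta u-f_T''(G)\,u\,|\nabla G|^2.
\]
Near the pole $V=\nabla u$, so the boundary term tends to $z_0$ as $\rho\to0$. By
\eqref{eq:colding},
\[
2z_0=\Theta_i(1)\le z_0+C\int_{\{\tau\le T+1\}}G^{3/8}|A|^2y^2
+C\int_{\{T\le\tau\le T+1\}}G^{4/3}y^4.
\]
Letting $i\to\infty$ and then $T\to\infty$, we contradict \eqref{eq:lim2} and
\eqref{eq:lim1}.
\end{proof}

If Proposition~\ref{prop:small} were false, there would be a sequence of
counterexamples with $R_i\to\infty$. By Lemma~\ref{lem:theta}, it would satisfy
the assumptions of Lemma~\ref{lem:limit}, and \eqref{eq:lim2} would give a
contradiction. \qed

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Let $\theta\in(0,1)$ be a small constant, chosen below. After a dilation, we may
assume that $R=R_1(d,\theta)+1$, and we have to bound $|A|(o)$. Let $\Omega$ be
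the open set $\{G>1\}$, with $o$ included. By \eqref{eq:green},
$F(\Omega)\subset B_1(F(o))$. So Proposition~\ref{prop:small} applies to the Green
function $G_x$ of every point $x\in\Omega$.

Decomposing the unit ball about $F(x)$ into dyadic annuli and using
\eqref{eq:green}, we get
\[
\int_{\{G_x\ge1\}}G_x^{13/8}\le C\sum_{l\ge0}2^{15l/8}\,2^{-2l}\le C.
\]
By the Cauchy--Schwarz inequality, $\int_{\{G_x\ge1\}}G_x|A|^2\le C\sqrt\theta$.
Hence, for $x\in\Omega$,
\[
k(x):=\int_\Omega G_x|A|^2\le\int_{\{G_x\ge1\}}G_x|A|^2+\int_\Omega G|A|^2
\le2C\sqrt\theta.
\]
We fix $\theta$ so that this is at most $\frac14$. The function $\psi=\frac14+k$
is smooth on $\Omega$, with $\frac14\le\psi\le\frac12$ and $-\Delta\psi=|A|^2$. By
\eqref{eq:simons}, the function $v=|A|^2/\psi$ satisfies
\[
\Delta v\ge\frac2\psi\,\big|\nabla|A|-|A|\nabla\log\psi\big|^2
+\frac{1-2\psi}{\psi^2}|A|^4\ge0.
\]
Since $\psi$ is positive and superharmonic, we have
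$\int\phi^2|\nabla\log\psi|^2\le4\int|\nabla\phi|^2$ for every Lipschitz $\phi$
with compact support in $\Omega$. By Lemma~\ref{lem:stokes}(1), we may take for
$\phi$ the product of $|A|$ and a cut-off in $G$. So $|A||\nabla\psi|\in L^2$ on
the slabs $\{2\le G\le t\}$.

Let $f$ be a smooth convex function with $f=0$ on $[0,2]$ and $f(s)=s-3$ for
$s\ge4$. By the last bound and \eqref{eq:finite}, Lemma~\ref{lem:stokes}(2)
applies to $V=f(G)\nabla v-v\nabla f(G)$, which satisfies
$\Div V\ge-vf''(G)|\nabla G|^2$. The boundary term tends to $-v(o)$. Therefore
\[
|A|^2(o)\le v(o)\le\int_Mv\,f''(G)|\nabla G|^2
\le C\int_{\{2\le G\le4\}}|A|^2y^2\le C,
\]
where the last inequality is Proposition~\ref{prop:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose $d\in[2,d_*)$ with $\boH^d(S)=0$. Theorem~\ref{th:local} with $U=\R^6$ and
$R\to\infty$ gives $A\equiv0$. So $F$ is a local isometry into $P\setminus S$ for
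some hyperplane $P$. Completeness over $\R^6\setminus S$ allows us to lift the
$C^1$ paths of $P\setminus S$, so $F$ is a covering of a component of this set.
Since $\boH^3(S)=0$, almost every translate of a polyhedral arc or disk of $P$
avoids $S$. Thus $P\setminus S$ is connected and simply connected, and $F$ is an
isometry onto it.
\end{proof}

\begin{rmk}\label{rmk:example}
Theorem~\ref{th:main} is false for singular sets of dimension $3$. Let
$H:\mathbb C\to\R^3$ be the standard conformal parametrization of the helicoid. It
is a proper embedding, and
$|A|^2dv=2\cosh^{-2}(\operatorname{Re}z)|dz|^2\le2|dz|^2$. Let
$\Gamma=\delta\mathbb Z^2$ and let $\Sigma$ be the universal cover of
$\mathbb C\setminus\Gamma$. By periodicity and scaling, the complete hyperbolic
metric $\lambda^2|dz|^2$ of $\mathbb C\setminus\Gamma$ satisfies
$\lambda\ge c/\delta$ for some universal $c>0$. The bottom of the spectrum of the
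hyperbolic plane is $\frac14$, and the Dirichlet integral is conformally
invariant. So, for $\delta$ small and $\phi\in C_c^1(\Sigma)$,
\[
\int_\Sigma|\nabla\phi|^2dv\ge\frac14\int_\Sigma\phi^2\lambda^2|dz|^2
\ge\int_\Sigma|A|^2\phi^2dv.
\]
Hence $\Sigma\times\R^3$ is a non-flat, two-sided, stable minimal hypersurface of
$\R^6$. It is complete over the complement of the closed set
$S=H(\Gamma)\times\R^3$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{Bel}
C.~Bellettini.
Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la
De Giorgi. arXiv:2310.01340.

\bibitem{CCMMR}
X.~Cabr\'e, G.~Catino, L.~Mari, P.~Mastrolia, and A.~Roncoroni.
Gradient estimates for the Green kernel under spectral Ricci bounds, and the
stable Bernstein theorem in $\R^4$. arXiv:2604.14393.

\bibitem{ChLi}
O.~Chodosh and C.~Li.
Stable minimal hypersurfaces in $\mathbf R^4$. arXiv:2108.11462.

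\bibitem{CLMS}
O.~Chodosh, C.~Li, P.~Minter, and D.~Stryker.
Stable minimal hypersurfaces in $\mathbf R^5$. arXiv:2401.01492.

\bibitem{Col}
T.~H. Colding.
New monotonicity formulas for Ricci curvature and applications. I.
{\em Acta Math.}, 209:229--263, 2012.

\bibitem{DoPe}
M.~do~Carmo and C.~K. Peng.
Stable complete minimal surfaces in $\mathbf R^3$ are planes.
{\em Bull. Amer. Math. Soc. (N.S.)}, 1:903--906, 1979.

\bibitem{FCSc}
D.~Fischer-Colbrie and R.~Schoen.
The structure of complete stable minimal surfaces in $3$-manifolds of nonnegative
scalar curvature. {\em Comm. Pure Appl. Math.}, 33:199--211, 1980.

\bibitem{GuLa}
R.~Gulliver and H.~B. Lawson, Jr.
The structure of stable minimal hypersurfaces near a singularity.
{\em Proc. Sympos. Pure Math.}, 44:213--237, 1986.

\bibitem{HLW}
H.~Hong, H.~Li, and G.~Wang.
The stable Bernstein theorem in $\R^7$. arXiv:2609.15720.

\bibitem{Maz}
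L.~Mazet.
Stable minimal hypersurfaces in $\R^6$. arXiv:2405.14676.

\bibitem{MPR}
W.~H. Meeks III, J.~P\'erez, and A.~Ros.
Local removable singularity theorems for minimal laminations.
{\em J. Differential Geom.}, 103:319--362, 2016.

\bibitem{MiXi}
P.~Minter and Z.~Xiao.
An optimal regularity theory for immersed stable minimal hypersurfaces with small
singular set. arXiv:2605.05041.

\bibitem{Pog}
A.~V. Pogorelov.
On the stability of minimal surfaces.
{\em Dokl. Akad. Nauk SSSR}, 260:293--295, 1981.

\bibitem{ScSi}
R.~Schoen and L.~Simon.
Regularity of stable minimal hypersurfaces.
{\em Comm. Pure Appl. Math.}, 34:741--797, 1981.

\bibitem{SSY}
R.~Schoen, L.~Simon, and S.~T. Yau.
Curvature estimates for minimal hypersurfaces.
{\em Acta Math.}, 134:275--288, 1975.

\bibitem{Sing}
The singular stable Bernstein problem in $\R^{n+1}$ for $3\le n\le5$.
Preprint, arXiv:2612.26779.

\end{thebibliography}
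\end{document}
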